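# A robust Hurwitz–Radon theorem for sums-of-squares formulas over arbitrary fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N_F(r,s)$ be the least $n$ for which a sums-of-squares formula of type $[r,s,n]$ exists over a field $F$ of characteristic not 2. We determine the excess $N_F(r,s)-s$ up to a factor polynomial in $r$, for all $r$, $s$ and $F$. For most $s$ it is exponential in $r$, whereas the known cohomological and $K$-theoretic obstructions give at most $r-1$. We also prove that a formula over any such field gives an odd map from a sphere to a real Stiefel manifold. This implies the theorems of Dugger–Isaksen and Xie and answers a question of Dugger and Isaksen.

## 1. Introduction

Throughout, $\operatorname{char}F\neq2$. A *formula of type $[r,s,n]$* over $F$ is an identity
$$(x_1^2+\dots+x_r^2)(y_1^2+\dots+y_s^2)=z_1^2+\dots+z_n^2$$
with each $z_i$ bilinear in $x$ and $y$. Necessarily $n\ge r,s$. Put
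$$\varphi(m)=\#\{0<l\le m: l\equiv0,1,2,4 \bmod 8\},\qquad \delta(r)=2^{\varphi(r-1)}.$$

### Previous results

The Hurwitz–Radon theorem says that a formula of type $[r,s,s]$ exists if and only if $\delta(r)\mid s$. In that case one exists with integer coefficients [Sh]. For general types over arbitrary fields, the best known necessary conditions are the following.

* Dugger and Isaksen proved the Hopf condition [DI1]. In [DI2] they proved that $2^{\lfloor (s-1)/2\rfloor-i+1}$ divides $\binom ni$ for $n-r<i\le\lfloor (s-1)/2\rfloor$.
* Xie [Xi] replaced $\lfloor (s-1)/2\rfloor$ by $\varphi(s-1)$, matching Atiyah's theorem over $\mathbb R$ [At].
* Dugger and Isaksen [DI3] extended Davis's $BP\langle2\rangle$ conditions to all fields. They asked in [DI3, §1] whether the $tmf$ conditions of [BDM] also extend.

In characteristic 0, K. Y. Lam and T. Y. Lam showed that a formula gives a nonsingular bilinear map $\mathbb R^r\times\mathbb R^s\to\mathbb R^n$. Over $\mathbb R$, Lam and Yiu obtained further restrictions from "hidden" nonsingular maps. See [Sh] for both.

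All these conditions are vacuous when $n\ge r+s-1$, because polynomial multiplication is a nonsingular map $\mathbb R^r\times \mathbb R^s\to\mathbb R^{r+s-1}$. I know of no earlier proof that $N_F(r,s)\ge r+s$ ever occurs, even for $F=\mathbb R$.

For formulas with *integer* coefficients and $r=s$, the bound $n=\Omega(r^{6/5})$ is known [HWY]. In the other direction, $N_{\mathbb C}(r,r)=O(r^{1.62})$ [Hr]. Zhang and Zhu [ZZ] recently showed that $N_F(r,s)$ can depend on $F$.

### New results

**Theorem A.** *Let $\Delta=\operatorname{dist}(s,\delta(r)\mathbb Z)$. For all $r,s\geq 1$ and all $F$,*
$$\frac{\Delta}{r^3}\ \le\ N_F(r,s)-s\ \le\ (r-1)\Delta .$$
*Moreover, with $c=\lfloor (r-1)/2\rfloor$,*
$$N_F(r,s)-s\ \ge\ \frac{\operatorname{dist}(s,2^c\mathbb Z)}{2r^{3/2}}.\tag{1}$$

The Hurwitz–Radon theorem is the statement that the excess vanishes exactly when $\Delta=0$. Theorem A also gives
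$$\max_s\,\bigl(N_F(r,s)-s\bigr)=2^{r/2+O(\log r)}.$$
Inequality (1) gives $N_F(r,s)\ge r+s$ for all $s$ outside a set of density $O(r^{5/2}2^{-r/2})$. For example, a formula of type $[64,2^{30},n]$ needs $n\ge2^{30}+2^{20}$. The earlier conditions cannot give more than $n\geq 2^{30}+63$.

For small $s$ we can remove the dependence on $r$.

**Theorem B.** *If $r\ge4\log_2s+7$, then*
$$N_F(r,s)\ \ge\ s+\frac{s}{8\log_2s+14}.$$

Theorems A and B are new in every characteristic, but they do not improve the known bounds when $r=s$ is large. The next theorem applies to all types.

**Theorem C.** *If a formula of type $[r,s,n]$ exists over $F$, there is a continuous map $g$ from $S^{r-1}$ to the manifold of orthonormal $s$-frames in $\mathbb R^n$ such that $g(-x)=-g(x)$.*

In characteristic 0 this follows from the Lam–Lam argument. It is new in characteristic $p$, and it has the following consequences over every $F$.

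* Interchanging $r$ and $s$, the sum of $r$ tautological line bundles on $\mathbb RP^{s-1}$ embeds in the trivial bundle of rank $n$. This is the hypothesis of Atiyah's argument, so the main theorems of [DI2] and [Xi] follow.
* The map $(x,y)\mapsto g(x)y$ induces an axial map $\mathbb RP^{r-1}\times\mathbb RP^{s-1}\to\mathbb RP^{n-1}$. Hence *every* obstruction to axial maps applies over $F$. This includes those of [DI1], [DI3] and [BDM], and it answers the question in [DI3].
* If $r=s<n$, then $\mathbb RP^{r-1}$ immerses in $\mathbb R^{n-1}$, by Hirsch's theorem.

To prove Theorems A and B, we use invariant theory to degenerate a formula to one with a large torus of symmetries. The quadratic form in $y$ may become singular in the process, and the key step (Proposition 2) bounds its loss of rank. The weights of the torus then reduce the problem to isoperimetry in the Boolean cube. Theorem C is proved independently in §5.

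## 2. Semistable Gram forms

In §§2–4 we assume that $F$ is algebraically closed, which is harmless for lower bounds. Let $X=F^r$ and $V=F^s$. Let $\mathcal G$ be the space of symmetric bilinear forms on $X\otimes V$.

Let $q(x)=b(x,x)$ be a quadratic form on $X$, with $b$ symmetric, and let $C$ be a symmetric bilinear form on $V$. Both may be degenerate. Call $G\in\mathcal G$ a *$(q,C)$-form* if
$$G(x\otimes v,x\otimes v')=q(x)\,C(v,v')\quad\text{for all }x,v,v'.$$
Polarizing gives
$$G(x\otimes v,x'\otimes v')+G(x'\otimes v,x\otimes v')=2b(x,x')\,C(v,v').\tag{2}$$
The space $W=(X\otimes V)/\operatorname{rad}G$ carries a nondegenerate form $\langle\ ,\,\rangle$. Write $A_xv\in W$ for the class of $x\otimes v$.

Call $G$ *semistable* if $f(G)\ne0$ for some homogeneous $SL(V)$-invariant polynomial $f$ on $\mathcal G$ of positive degree.

A formula of type $[r,s,n]$ defines a linear map $X\otimes V\to F^n$. Pulling back the dot product gives a $(q,C)$-form of rank at most $n$, where $q$ and $C$ are the standard forms. It is semistable: take $f(G)=\det G(x\otimes\cdot\,,x\otimes\cdot)$ for a fixed $x$ with $q(x)\neq0$.

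We use the following standard facts, valid in all characteristics [MFK, Ch. 1 and its appendix]. There is a good quotient $\pi:\mathbb P(\mathcal G)^{ss}\to M$ by $SL(V)$, and $M$ is projective. The map $\pi$ sends closed invariant sets to closed sets, and so does $\pi\times\mathrm{id}_Z$ for any variety $Z$. Each fibre of $\pi$ contains exactly one orbit closed in $\mathbb P(\mathcal G)^{ss}$. The commuting action of $GL(X)$ descends to $M$.

Our first lemma produces a large zero block, as in the theory of noncommutative rank (compare [FR]).

**Lemma 1.** *Let $G$ be a $(q,C)$-form with $\operatorname{rank}q\le1$. There are subspaces $K,K'\subseteq V$ with*
$$G(X\otimes K,X\otimes K')=0,\qquad \operatorname{codim}K+\operatorname{codim}K'\le\operatorname{rank}G.$$
*Given $0\ne e\in\operatorname{rad}q$, they can be chosen inside $\ker A_e$.*

*Proof.* We induct on $\dim X$. If $\operatorname{rad}q=0$, then $\dim X\le1$. Take $K=V$ and $K'=\{v:X\otimes v\subseteq\operatorname{rad}G\}$.

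Otherwise let $0\ne e\in\operatorname{rad}q$. Put $N=\ker A_e$, $I=A_eV$ and $t=\dim I=\operatorname{codim}N$. Since $q(e)=0$, the space $I$ is totally isotropic. For $v\in N$, equation (2) gives
$$\langle A_xv,A_ev'\rangle=-\langle A_ev,A_xv'\rangle=0,$$
so $A_xN\subseteq I^\perp$ for every $x$. The restriction of $G$ to $X\otimes N$ therefore has rank at most $\dim (I^\perp/I)=\operatorname{rank}G-2t$.

This restriction descends to $(X/Fe)\otimes N$. By induction there are suitable $K,K'\subseteq N$ whose codimensions in $N$ sum to at most $\operatorname{rank}G-2t$. Their codimensions in $V$ sum to at most $\operatorname{rank}G$. ∎

**Proposition 2.** *Let $G$ be a semistable $(q,C)$-form with $q\ne0$ and $\operatorname{rank}G\le n$. Then*
$$\operatorname{rank}C\ \ge\ s-(r-1)(n-s).$$

*Proof.* **Step 1: reduction to $q=x_1^2$.** Let $\rho=\operatorname{rank}C$. Consider the set of pairs
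$$([G'],[q'])\in\mathbb P(\mathcal G)^{ss}\times\mathbb P(S^2X^*)$$
such that $\operatorname{rank}G'\le n$ and $G'$ is a $(q',C')$-form for some $C'$ of rank at most $\rho$. Write $\sigma(x)=G'(x\otimes\cdot\,,x\otimes\cdot)$. The last condition says that
$$q'(x)\sigma(x')=q'(x')\sigma(x)\quad\text{and}\quad \operatorname{rank}\sigma(x)\le\rho\qquad\text{for all }x,x'.$$
So the set is closed, and it is $SL(V)$-invariant. Its image in $M\times\mathbb P(S^2X^*)$ is therefore closed. Since $M$ is projective, its image in $\mathbb P(S^2X^*)$ is closed too.

This last image is $GL(X)$-stable and contains $[q]$. Diagonalizing $q$ and letting all coordinates but one shrink to zero shows that it contains $[x_1^2]$. It therefore suffices to treat $q=x_1^2$.

**Step 2: a weight inequality.** Let $e_1,\dots,e_r$ be the standard basis of $X$. A basis $(v_a)$ of $V$ gives coordinates $G_{ja,lb}=G(e_j\otimes v_a,e_l\otimes v_b)$ on $\mathcal G$.

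Choose a homogeneous invariant $f$ of degree $d>0$ with $f(G)\ne0$. We may take $f$ to be a weight vector for the diagonal torus of $GL(X)$. Then every monomial of $f$ contains the $X$-index $i$ exactly $d_i$ times, where $d_i$ does not depend on the basis of $V$. By $SL(V)$-invariance, every monomial contains each $V$-index exactly $2d/s$ times, in every basis of $V$.

Suppose that real numbers $w_{jl}=w_{lj}$ and $\nu_a$ satisfy $w_{jl}\le\nu_a+\nu_b$ whenever $G_{ja,lb}\ne0$. Sum this inequality over the $d$ factors of a monomial of $f$ that does not vanish at $G$. We obtain
$$\sum_{\text{factors}}w_{jl}\ \le\ \frac{2d}{s}\sum_a\nu_a.\tag{3}$$

**Step 3: $d_i\le d(n-s)/s$ for $i\ge2$.** Apply Lemma 1 with $e=e_i$. Choose a basis of $V$ containing bases of both $K$ and $K'$. With brackets denoting truth values, put
$$\nu_a=\tfrac12\bigl([v_a\notin K]+[v_a\notin K']\bigr),\qquad w_{jl}=1+[j=i]+[l=i].$$
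Suppose $G_{ja,lb}\ne0$. We check that $w_{jl}\le \nu_a+\nu_b$.

* The pair $(v_a,v_b)$ lies in neither $K\times K'$ nor $K'\times K$, so $\nu_a+\nu_b\ge1$.
* The case $j=l=i$ cannot occur, since $q(e_i)=0$.
* If exactly one of $j,l$ equals $i$, then (2) shows that neither $v_a$ nor $v_b$ lies in $\ker A_{e_i}$. Hence $\nu_a=\nu_b=1$.

Since $\sum\nu_a\le n/2$, inequality (3) gives $d+d_i\le dn/s$.

**Step 4.** Now choose a basis of $V$ that diagonalizes $C$. Put $w_{11}=1$ and all other $w_{jl}=0$. Put $\nu_a=\frac12$ if $C(v_a,v_a)\ne0$, and $\nu_a=0$ otherwise. Since $G_{1a,1b}=C(v_a,v_b)$, inequality (3) applies. In any monomial of $f$, at least $d-\sum_{i\ge2}d_i$ factors have $j=l=1$. Hence
$$d-(r-1)\frac{d(n-s)}s\ \le\ \frac ds\operatorname{rank}C.\qquad∎$$

## 3. Degeneration to a graded formula

Let $c=\lfloor (r-1)/2\rfloor$, and let $q$ be the standard form on $X$. Let $E=(\mathbb Z/2)^c$, with basis $\varepsilon_1,\dots,\varepsilon_c$. Relabel the orthonormal basis of $X$ as
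$$\mathcal B=\{e_0,\ e_1,e_1',\ \dots,\ e_c,e_c'\},\quad\text{together with }e_0'\text{ if }r\text{ is even}.$$
Assign degrees $|e_0|=|e_0'|=0$ and $|e_i|=|e_i'|=\varepsilon_i$ for $i\ge1$.

**Proposition 3.** *Suppose a formula of type $[r,s,s+k]$ exists. Then there are an abelian group $\Gamma\supseteq E$, finite-dimensional $\Gamma$-graded spaces $U$ and $W$, and linear maps $A_z:U\to W$ for $z\in\mathcal B$, with the following properties.*

1. *$s-(r-1)k\le\dim U\le s$ and $\dim W\le s+k$.*
2. *$U$ and $W$ carry nondegenerate symmetric forms that pair degree $a$ with degree $-a$.*
3. *$A_zU_a\subseteq W_{a+|z|}$.*
4. *The adjoints $B_z:W\to U$ satisfy $B_zA_z=1$, and $B_zA_{z'}=-B_{z'}A_z$ for $z\ne z'$.*

*Proof.* Let $T=SO_2^c$ act on $X$ by rotating the planes spanned by $e_i,e_i'$ for $1\le i\le c$. This is a torus with character group $\mathbb Z^c$. Its weights on the $i$th plane are plus and minus the $i$th basis vector.

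Let $Z\subseteq\mathbb P(\mathcal G)^{ss}$ consist of the $(q,C)$-forms of rank at most $s+k$, with $C$ arbitrary. It is nonempty, closed, and stable under $T\times SL(V)$. By Borel's fixed point theorem [Bo, 10.4], $T$ fixes a point of the projective variety $\pi(Z)$. The unique closed $SL(V)$-orbit over that point lies in $Z$ and is $T$-stable. Take $[G]$ in this orbit.

Scalars in $GL(V)$ rescale $G$ arbitrarily. So the stabilizer of $G$ in $T\times GL(V)$ surjects onto $T$. A maximal torus $T'$ of the reduced stabilizer also surjects onto $T$ [Bo, 11.14]. Thus the character group $\Lambda$ of $T'$ contains $\mathbb Z^c$.

The torus $T'$ preserves $G$ and $q$, and hence $C$. Let $U$ be a $T'$-stable complement to $\operatorname{rad}C$ in $V$, equipped with the form $C$. Let $W=(X\otimes V)/\operatorname{rad}G$. Grade $X$, $U$ and $W$ by the images of their weights in $\Gamma=\Lambda/2\mathbb Z^c$. Each $z\in\mathcal B$ is then homogeneous of degree $|z|$.

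Property 1 follows from Proposition 2. Properties 2 and 3 follow from $T'$-invariance, and property 4 is equation (2). ∎

Properties 2 and 3 also imply $B_zW_a\subseteq U_{a+|z|}$.

## 4. Proofs of Theorems A and B

### 4.1. Isoperimetry

Regard each coset of $E$ as a $c$-dimensional cube, with edges $\{a,a+\varepsilon_i\}$. For a set $S$ of vertices, let $\partial S$ be the set of vertices outside $S$ that have a neighbour in $S$. The following approximate form of Harper's theorem is known (see [CEK]). We include the short proof.

**Lemma 4.** *For every subset $S$ of the $c$-cube, $\min(|S|,2^c-|S|)\le\sqrt{2c}\,|\partial S|$.*

*Proof.* The case $c=0$ is trivial. Let $\alpha$ and $\beta$ be the densities of $S$ and $\partial S$, and put $h=\alpha(1-\alpha)\le\frac14$. Since $\min(\alpha,1-\alpha)\le2h$, it suffices to show $\beta\ge\sqrt{2/c}\,h$. This is clear for $c=1$.

For $c\ge2$, let $S$ have densities $\alpha\pm t$ in two opposite facets, with $t\ge0$. The edges between the facets give $\beta\ge t$, so we may assume $t\le\sqrt{2/c}\,h$. Then $t^2\le h/(2c)$. Induction within the two facets gives
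$$\beta\ \ge\ \sqrt{\tfrac2{c-1}}\,(h-t^2)\ \ge\ \sqrt{\tfrac2{c-1}}\Bigl(1-\frac1{2c}\Bigr)h\ \ge\ \sqrt{\tfrac2c}\,h.\qquad∎$$

Fix a formula of type $[r,s,n]$ with $n=s+k$, and apply Proposition 3. Put $u(a)=\dim U_a$ and $w(a)=\dim W_a$. Each $A_z$ is injective, so
$$u(a)\le w(a),\qquad u(a)\le w(a+\varepsilon_i)\quad(1\le i\le c).\tag{4}$$
For a coset $Q$ of $E$ in $\Gamma$, put
$$s_Q=\sum_{a\in Q}u(a),\qquad k_Q=\sum_{a\in Q}\bigl(w(a)-u(a)\bigr)\ge0.$$
Property 1 gives
$$0\le s-\sum_Qs_Q\le(r-1)k,\qquad\sum_Qk_Q\le rk.\tag{5}$$

For $j\ge1$, let $S_j=\{a\in Q:u(a)\ge j\}$ and $S_j'=\{a\in Q:w(a)\ge j\}$. By (4), $S_j\cup\partial S_j\subseteq S_j'$. Hence $\sum_j|\partial S_j|\le k_Q$.

Let $m_Q$ be the number of $j$ with $|S_j|>2^{c-1}$. The sets $S_j$ are nested, so Lemma 4 gives
$$\sum_{a\in Q}|u(a)-m_Q|=\sum_j\min(|S_j|,2^c-|S_j|)\le\sqrt{2c}\,k_Q.\tag{6}$$
In particular, $|s_Q-2^cm_Q|\le\sqrt{2c}\,k_Q$. Summing over $Q$ and using (5),
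$$\operatorname{dist}(s,2^c\mathbb Z)\le(1+\sqrt{2c})\,rk\le2r^{3/2}k.$$
This proves (1).

### 4.2. The last factor of 2

We have $\delta(r)=2^c$ for $r\equiv0,1,7\pmod 8$. In these cases (1) already gives $\Delta\le r^3k$. In all other cases $\delta(r)=2^{c+1}$, and
$$c\equiv1,2\pmod4,\qquad\text{or}\qquad c\equiv0\pmod 4\ \text{ and }r\text{ is even}.\tag{7}$$

**Lemma 5.** *Assume (7). If $Q=-Q$, then $u(a)$ is odd for at most $(c+2)^2k_Q$ elements $a\in Q$.*

*Proof.* The element $\eta=2a$ lies in $E$ and does not depend on $a\in Q$. Also $a+\eta=-a$. Write $\eta=\sum_{i\in J}\varepsilon_i$.

We first choose distinct $z_1,\dots,z_\ell\in\mathcal B$ with
$$\sum_j|z_j|=\eta,\qquad\ell\equiv2\pmod4,\qquad\ell\le c+2.$$
Start with the $e_i$ for $i\in J$, and add $e_0$ if $|J|$ is odd. If the resulting number of vectors is divisible by 4, add two more as follows. If some $i\in\{1,\dots,c\}$ is missing from $J$, add $e_i,e_i'$. Otherwise $|J|=c$, and (7) forces $4\mid c$ and $r$ even. Then $e_0$ is still unused, and we add $e_0,e_0'$.

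The operator
$$\Omega=B_{z_\ell}A_{z_{\ell-1}}\cdots B_{z_2}A_{z_1}$$
maps $U_a$ to $U_{-a}$. Its adjoint $\Omega^*$ is the same product with the order of the $z_j$ reversed.

For $a\in Q$, attach a space to each $I\subseteq\{1,\dots,\ell\}$: the component of degree $a+\sum_{j\in I}|z_j|$ in $U$ if $|I|$ is even, and in $W$ if $|I|$ is odd. Call an edge $\{I,I\cup\{j\}\}$ of this $\ell$-cube *tight for $a$* if its two spaces have equal dimension. In that case $A_{z_j}$ and $B_{z_j}$ are mutually inverse isomorphisms between them. For a fixed edge, the differences of dimension are nonnegative and sum to $k_Q$ over $a\in Q$. So each edge fails to be tight for at most $k_Q$ values of $a$.

An ordering of the $z_j$ is a monotone path from $\varnothing$ to $\{1,\dots,\ell\}$. Fix a sequence of $\binom\ell2$ adjacent transpositions that reverses the order. The paths that occur use at most $\ell+2\binom\ell2=\ell^2$ edges. For all but $\ell^2k_Q$ values of $a$, all these edges are tight. Fix such an $a$.

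We claim that each transposition, say of $z$ and $z'$, changes the sign of the product on $U_a$. If the corresponding square starts at a component of $U$, this is property 4. If it starts at a component of $W$, use
$$B_z\,(A_{z'}B_z+A_zB_{z'})\,A_z=B_zA_{z'}+B_{z'}A_z=0.$$
The outer maps $A_z$ and $B_z$ run along tight edges of the square, so they can be cancelled. This proves the claim.

Since $\binom\ell2$ is odd, $\Omega^*=-\Omega$ on $U_a$. Also $\Omega:U_a\to U_{-a}$ is bijective. Thus $(v,v')\mapsto\langle\Omega v,v'\rangle$ is a nondegenerate alternating form on $U_a$, and $u(a)$ is even. ∎

*Proof of Theorem A.* For the lower bound it remains to treat case (7). There are three kinds of coset.

* Suppose $Q\ne-Q$. Property 2 gives $s_Q=s_{-Q}$ and $k_Q=k_{-Q}$. So $s_Q+s_{-Q}$ is within $\sqrt{2c}\,(k_Q+k_{-Q})$ of $2^{c+1}m_Q$.
* Suppose $Q=-Q$ and $m_Q$ is even. Then $s_Q$ is within $\sqrt{2c}\,k_Q$ of $2^{c+1}\mathbb Z$.
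* Suppose $Q=-Q$ and $m_Q$ is odd. Every $a\in Q$ has $u(a)\ne m_Q$ or $u(a)$ odd. By (6) and Lemma 5,
$$\operatorname{dist}(s_Q,2^{c+1}\mathbb Z)\le2^c\le\bigl(\sqrt{2c}+(c+2)^2\bigr)k_Q.$$

Summing and using (5), we get
$$\Delta\le\bigl(1+\sqrt{2c}+(c+2)^2\bigr)\,rk.$$
For $c\ge2$ the bracket is at most $(2c+1)^2\le r^2$. For $2\le r\le4$ we have $\Delta\le2$, and the display shows that $\Delta=0$ if $k=0$. So $\Delta\le r^3k$ in all cases.

For the upper bound we use formulas with integer coefficients, which exist over every field. We may assume $r\ge2$. If $s=m\delta(r)-\Delta$, restrict a Hurwitz–Radon formula to obtain type $[r,s,s+\Delta]$. If $s=m\delta(r)+\Delta$, add the trivial formula of type $[r,\Delta,r\Delta]$ to a Hurwitz–Radon formula. The result has type $[r,s,s+(r-1)\Delta]$. ∎

### 4.3. Proof of Theorem B

Take a formula of type $[r,s,n]$ with $n=s+k$. We may assume $n\le2s$. Put $c=\lceil2\log_2n\rceil$. Then $2c+1\le4\log_2s+7\le r$. Setting some variables to zero, we may assume $r=2c+1$.

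The edge-isoperimetric inequality [Ha] says that a subgraph of a cube with $t$ vertices has average degree at most $\log_2t$. Every vertex of $S_j$ lies in $S_j'$, together with all $c$ of its neighbours. Since $|S_j'|\le n$, it follows that $c|S_j|\le|S_j'|\log_2n$.

Summing over $j$ and $Q$ gives $c\dim U\le n\log_2n$, so $\dim U\le n/2$. On the other hand, $\dim U\ge s-2ck=n-(2c+1)k$. Therefore
$$k\ \ge\ \frac n{2(2c+1)}\ \ge\ \frac s{8\log_2s+14}.\qquad∎$$

## 5. Proof of Theorem C

Dugger and Isaksen [DI3] used étale homotopy theory to obtain an axial map after 2-completion. We apply their comparison method to Stiefel varieties and then remove the completion.

If $n=s$, a real formula exists by the Hurwitz–Radon theorem. If $n=s+1$, Adem's theorem ([Ad]; see [Sh, Ch. 14]) says that $\delta(r)$ divides $s$ or $s+1$, so again a real formula exists. A real formula gives the required map directly. We therefore assume $n-s\ge2$.

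Let $\mathrm{St}_{n,s}$ be the scheme over $\mathbb Z[1/2]$ of $n\times s$ matrices $A$ with $A^{\mathsf T}A=I$. Let $Y_{n,s}=\mathrm{St}_{n,s}/\{\pm1\}$, and put $P=\mathrm{St}_{n,s}(\mathbb R)/\{\pm1\}$. The real Stiefel manifold is simply connected, so $\pi_1P=\mathbb Z/2$.

It suffices to find a map $\mathbb RP^{r-1}\to P$ that pulls the double cover of $P$ back to $S^{r-1}$. There is a map $\mathbb RP^2\to P$ inducing an isomorphism on $\pi_1$, so we may assume $r\ge4$.

The inclusions $O(m)\subset O_m(\mathbb C)$ are homotopy equivalences. Hence so are the inclusions $P\subset Y_{n,s}(\mathbb C)$ and $\mathbb RP^{r-1}\subset Y_{r,1}(\mathbb C)$.

Write the formula as $z=A(x)y$. Then $x\mapsto A(x)$ is an odd morphism $\mathrm{St}_{r,1}\to\mathrm{St}_{n,s}$ over $F$. It induces a morphism
$$(Y_{r,1})_F\longrightarrow(Y_{n,s})_F\tag{8}$$
compatible with the double covers. By the Nullstellensatz we may take $F=\mathbb C$ or $F=\overline{\mathbb F}_p$. In the first case we are done.

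Let $F=\overline{\mathbb F}_p$. Let $R$ be its ring of Witt vectors, and fix an embedding $R\subset\mathbb C$.

**Lemma 6.** *Let $Y$ be $Y_{r,1}$ or $Y_{n,s}$. The maps $Y_F\to Y_R\leftarrow Y_{\mathbb C}$ induce isomorphisms on $H^*_{\text{ét}}(-;\mathbb F_2)$.*

*Proof.* We first prove the same statement for $\mathrm{St}_{m,j}$ with $j<m$, by induction on $j$. For $j=0$ it holds because $R$ is strictly henselian.

Over $R$, the projection $f:\mathrm{St}_{m,j}\to\mathrm{St}_{m,j-1}$ is the unit sphere bundle of a nondegenerate quadratic bundle of rank $m-j+1\geq 2$. So it is the complement of a smooth relative divisor in a smooth projective quadric bundle. By the Gysin sequence and the smooth and proper base change theorems [Mi, Ch. VI], the sheaves $R^bf_*\mathbb F_2$ are locally constant and commute with base change.

The base is flat over $R$, so each of its components has a complex point. There the stalk is $H^b(S^{m-j};\mathbb F_2)$, which is $0$ or $\mathbb F_2$. These groups have no nontrivial automorphisms, so the sheaves are constant. Comparing Leray spectral sequences completes the induction.

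Comparing the Hochschild–Serre spectral sequences of the double covers now gives the statement for $Y$. ∎

For a space or a noetherian scheme $Z$, let $\widehat Z$ denote the 2-profinite completion of its homotopy type or étale homotopy type. We use three standard facts.

**(a)** A map inducing an isomorphism on mod 2 cohomology induces an equivalence of completions [AM, §4], [Mo].

**(b)** For a complex variety $Z$ there is a natural equivalence $\widehat Z\simeq\widehat{Z(\mathbb C)}$ [AM, §12], [Fr, Ch. 8].

**(c)** Since $P$ is a finite complex, the homotopy limit of $\widehat P$ is the Bousfield–Kan 2-completion $P^\wedge$ [Mo]. Since $\pi_1P$ is a finite 2-group, $P\to P^\wedge$ is an isomorphism on $\pi_1$ and induces $\pi_iP\to\pi_iP\otimes\mathbb Z_2$ for $i\ge2$ [BK, II.5 and VI.5]. Here $\mathbb Z_2$ denotes the 2-adic integers, and the groups $\pi_iP$ are finitely generated.

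By Lemma 6, (a) and (b), the morphism (8) gives a map $\widehat{\mathbb RP^{r-1}}\to\widehat P$. It preserves the classes of the double covers, because these covers are defined over $R$. By (c) we obtain a map of spaces
$$h:\mathbb RP^m\to P^\wedge,\qquad m=r-1\ge3,$$
which is an isomorphism on $\pi_1$. We remove the completion in two steps.

*Below the top cell.* Regard $P$ as a subspace of $P^\wedge$. The pair is 1-connected. By (c), for $i\ge2$ the group $\pi_i(P^\wedge,P)$ is abelian and fits into an exact sequence
$$0\to(\mathbb Z_2/\mathbb Z)^{\operatorname{rank}\pi_iP}\to\pi_i(P^\wedge,P)\to(\text{odd torsion of }\pi_{i-1}P)\to0.$$
Multiplication by 2 is bijective on the outer groups, and hence on the middle one.

The obstructions to deforming $h$ into $P$, skeleton by skeleton, lie in the groups $H^i(\mathbb RP^m;\pi_i(P^\wedge,P))$ with local coefficients. For $2\le i<m$ these equal the group cohomology $H^i(\mathbb Z/2;\pi_i(P^\wedge,P))$, which vanishes. So $h|_{\mathbb RP^{m-1}}$ is homotopic to a map $h':\mathbb RP^{m-1}\to P$.

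*The top cell.* View $\mathbb RP^{m-1}$ as a skeleton of $\mathbb RP^\infty$. Let
$$o\in C^m(\mathbb RP^\infty;\pi_{m-1}P)\cong\pi_{m-1}P$$
be the obstruction cocycle for extending $h'$ over the $m$-cell. The map $h'$ does extend as a map to $P^\wedge$. So $o$ vanishes in $\pi_{m-1}P\otimes\mathbb Z_2$, and therefore has odd order.

The class of $o$ lies in $H^m(\mathbb Z/2;\pi_{m-1}P)$, which is killed by 2. This class is therefore zero. By obstruction theory, $h'|_{\mathbb RP^{m-2}}$ extends to a map $\mathbb RP^m\to P$. Since $m-2\ge1$, the extension is an isomorphism on $\pi_1$. Its lift to the double covers is the required odd map. ∎
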